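# Bound states of arbitrary shape for scalar field equations with fractional operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite energy solutions of $(-\Delta+a)^su=f(u)$ in $\mathbf R^N$, where $N\ge2$, $0<s\le1$, $a>0$, and $f$ is an odd $C^{1,\gamma}$ nonlinearity of Berestycki–Lions type. We prove that, after rescaling, such solutions concentrate on any prescribed compact connected set. In particular, in every dimension $N\geq 2$ there are infinitely many solutions with no symmetry. Least energy solutions are not assumed to be unique, isolated or nondegenerate.

## 1. Introduction

This paper concerns the geometry of solutions of
$$(-\Delta+a)^su=f(u)\quad\text{in }\mathbf R^N,\qquad u\in H^s(\mathbf R^N).\tag{1.1}$$
Here $N\ge2$, $0<s\le1$, $a>0$, and the operator has symbol $(|\xi|^2+a)^s$. Put $F(t)=\int_0^tf$ and $2_s^*=2N/(N-2s)$. When $N=2$ and $s=1$, the symbol $2^*_s$ stands for any finite exponent larger than $2$. We assume:

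- **(F0)** $f$ is odd and $f\in C^{1,\gamma}_{\rm loc}(\mathbf R)$ for some $\gamma\in(0,1)$.
- **(F1)** $f'(0)<a^s$.
- **(F2)** $\limsup_{t\to\infty}f(t)/t^{2^*_s-1}\le0$.
- **(F3)** $F(\zeta)>a^s\zeta^2/2$ for some $\zeta>0$.

Apart from the regularity in (F0), these are the positive mass conditions of Berestycki and Lions. They allow all subcritical powers, as well as cubic–quintic and saturable models. The energy is
$$I(u)=\frac12\|(-\Delta+a)^{s/2}u\|_{L^2}^2-\int_{\mathbf R^N}F(u)\,dx .$$

We first recall what is known. Least energy solutions and infinitely many radial solutions were found in [BL, BGK] for $s=1$ and in [I1] for $s<1$. Berestycki and Lions asked about nonradial solutions. For $s=1$ and $N\ge4$ these were obtained in [BW, LU], and for general $f$ in [Me, JL]; see [JiL] for multiplicity when $N=5$. Ikoma [I2] treated fractional operators: there is one nonradial solution if $N\ge4$, and there are infinitely many if $N=4$ or $N\ge6$. His solutions, like those of [BW, Me, JL], are invariant under a continuous group of rotations, which is what restores compactness.

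Gluing methods give solutions with less symmetry, provided that $s=1$ and the least energy solution is nondegenerate. Musso, Pacard and Wei [MPW] constructed solutions invariant under the product of a dihedral group and $O(N-2)$. Ao, Musso, Pacard and Wei [AMPW] constructed solutions without any symmetry when $N=2$, starting from balanced planar networks.

These works leave two questions.

- Does (1.1) have solutions without symmetry in every dimension, for fractional operators, and for general $f$?
- More generally, which shapes can a solution have?

Our main result answers the second question for connected shapes.

**Theorem 1.1.** *Assume* (F0)–(F3). *There is $\delta_0>0$ with the following property. For every nonempty compact connected set $\Sigma\subset\mathbf R^N$ there are sign-changing solutions $u_n$ of* (1.1) *and numbers $R_n\to\infty$ such that $I(u_n)\to\infty$ and, for each $\delta\in(0,\delta_0)$,*
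$$R_n^{-1}\{x:|u_n(x)|\ge\delta\}\longrightarrow\Sigma\quad\text{in the Hausdorff distance}.$$
*Up to an error $o(1)$ in $L^\infty$, each $u_n$ is a finite sum of least energy solutions, and the mutual distances of their centres tend to infinity.*

The answer to the first question follows.

**Theorem 1.2.** *Assume* (F0)–(F3). *Then* (1.1) *has solutions $u_n$ with $I(u_n)\to\infty$ such that the identity is the only isometry of $\mathbf R^N$ preserving $|u_n|$.*

**Remark 1.3.** To our knowledge, Theorem 1.1 is new even for $-\Delta u+u=u^3$ in the plane, and Theorem 1.2 is new even for pure powers when $N\ge3$ or $s<1$. The proofs use exponential decay. They do not cover $a=0$ with $s<1$, the zero mass case, or merely continuous $f$.

We now describe the proofs. Least energy solutions of equal sign attract and those of opposite sign repel. A long chain of them therefore acts as a bar under tension or compression, and a self-stressed framework of such bars should carry a solution. This idea comes from [MPW, AMPW]; see also [Ka, Ma]. Our condition (L2) below is a quantitative form of the closability condition of [AMPW], and (L1) is modelled on the stress energy of [CW]. Working with the whole compact set of least energy solutions, in place of one nondegenerate solution, is in the spirit of [BJ].

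There are three further ingredients.

1. We introduce a class of frameworks, built by adding exponentially weaker bars step by step, which is dense among compact connected sets in every dimension.
2. We show that their equilibria survive bounded changes in the strength of each interaction. Such changes cannot be avoided when least energy solutions are not unique.
3. We minimize over the degenerate directions, while treating the positions as a saddle.

Section 2 contains the finite dimensional results. Section 3 reduces (1.1) to finite dimensions. Section 4 proves Theorems 1.1 and 1.2.

## 2. Abstract results

We regard $\mathbf R^j$ as $\mathbf R^j\times\{0\}\subset\mathbf R^N$. When a large parameter $\ell$ is present, $X\lesssim Y$ means $X\le C\ell^CY$ with $C$ independent of $\ell$.

### 2.1. Trusses

A *bar* $e$ is a segment with edge vector $v_e$ and length $L_e$. Its endpoints are *joints*. A displacement $\dot v$ of the joints changes $v_e$ by $\dot v_e$, and it is a *flex* if $v_e\cdot\dot v_e=0$ for all $e$. A family of numbers $(\xi_e)$ is a *balanced stress* if $\sum\xi_ev_e\cdot\dot v_e/L_e=0$ for all displacements.

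Consider a positively oriented simple polygon in $\mathbf R^2$ with vertices $x_i$, $i\in\mathbf Z/q$. Write $x_{i+1}-x_i=L_i\mathbf t_i$ with $|\mathbf t_i|=1$, and let $\mathbf n_i$ be the inner normal. Suppose that the angle $\theta_i$ from $\mathbf t_{i-1}$ to $\mathbf t_i$ satisfies $0<|\theta_i|<\pi/3$. For $D>0$ put
$$x_i^+=x_i+D\,\frac{\mathbf n_{i-1}+\mathbf n_i}{1+\cos\theta_i},\qquad \Delta_i=D\Big(\tan\frac{\theta_i}2+\tan\frac{\theta_{i+1}}2\Big).$$
Then $x^+_{i+1}-x_i^+=(L_i-\Delta_i)\mathbf t_i$. The two polygons and the rungs $[x_i,x_i^+]$ form a *ladder* if $L_i>\Delta_i$ and the bars meet only at common joints.

Let $\xi^0$ equal $-1$ on the outer sides, $1$ on the inner sides, and $2\sin(\theta_i/2)$ on the rungs. This stress is balanced. It is the only one up to a factor, since the three bars at each joint are pairwise nonparallel. Given $B>0$, we call the ladder *admissible* if:

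- **(L1)** On flexes in $\mathbf R^N$, the kernel of $Q(\dot v)=\sum\xi^0_e|\dot v_e|^2/L_e$ consists of the infinitesimal rigid motions.
- **(L2)** The number $\mathcal V=\sum\xi^0_eL_e\log|\xi^0_e|$ satisfies $|\mathcal V|\ge4B\sum|\xi^0_e|L_e$.

**Lemma 2.1.** (i) *If $N=2$, every smooth Jordan curve is a Hausdorff limit of admissible ladders.*

(ii) *For any $N\geq 2$, the ladder formed by a regular $q$-gon and its concentric copy of half the size is admissible for large $q$.*

*Proof.* Fix a smooth Jordan curve and a small $D$. Take $q$ equally spaced vertices on the curve, or a sufficiently small perturbation of them. Then $|\theta_i|\le C/q$ and $\sum\theta_i=2\pi$. Hence $\sum|\xi^0_e|L_e\le C$, while
$$\mathcal V=2D\sum_i\tan\frac{\theta_i}2\,\log\Big|2\sin\frac{\theta_i}2\Big|=-2\pi D\log q+O(1).$$
This gives (L2) for large $q$, in both cases.

In a planar flex, the $i$-th rung rotates with some angular velocity $\beta_i$. Taking the $\mathbf t_i$-component around the $i$-th quadrilateral gives $D\beta_i=D\beta_{i+1}$. Rigid motions lie in the kernel of $Q$, so we may assume $\beta_i=0$. Then $\dot x_i^+=\dot x_i$ and $\dot x_{i+1}-\dot x_i=\gamma_i\mathbf n_i$, where $\sum\gamma_i\mathbf n_i=0$, and
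$$Q=\sum_i\frac{\Delta_i\,\gamma_i^2}{L_i(L_i-\Delta_i)}.$$
This form is nondegenerate on $\{\sum\gamma_i\mathbf n_i=0\}$ provided that all $\Delta_i\ne0$ and
$$\det\sum_i\frac{L_i(L_i-\Delta_i)}{\Delta_i}\,\mathbf n_i\otimes\mathbf n_i\ne0 .\tag{2.1}$$
In case (ii) this holds because all $\Delta_i>0$.

In case (i), first perturb the vertices so that all $\theta_i$ and $\Delta_i$ are nonzero. Then keep the directions fixed and vary $(L_i)$ in the linear space $\{\sum L_i\mathbf t_i=0\}$. The determinant is a polynomial on this space. Its top degree part is positive at a nonzero vector supported on three consecutive sides along which the curve has positive curvature. Thus (2.1) holds after an arbitrarily small perturbation.

It remains to treat normal displacements in case (ii). Each normal component is an arbitrary function on the joints. Let $R_1<R_2$ be the circumradii and put $R=R_2-R_1$. On the Fourier mode $j$, the form $Q$ is a positive multiple of
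$$\begin{pmatrix}x/R_1+1/R&-1/R\\-1/R&-x/R_2+1/R\end{pmatrix},\qquad x=\frac{\sin^2(\pi j/q)}{\sin^2(\pi/q)} .$$
The determinant is $x(1-x)/(R_1R_2)$, which vanishes only for $j=0,\pm1$. So the kernel has dimension three and consists of the affine functions. These are rigid motions. ∎

Let $\mathcal F$ be a finite union of bars. A *star* over $\mathcal F$ consists of a new joint $p$ and new bars $[p,a_0],\dots,[p,a_d]$ subject to three requirements:

- Each *anchor* $a_i$ is an interior point of a bar of $\mathcal F$, called its *host*, and lies on no other bar of $\mathcal F$.
- The segments $[p,a_i)$ do not meet $\mathcal F$.
- The angles between the new bars at $p$, and between each new bar and the line of its host, exceed $60^\circ$.

We allow three kinds of stars.

- A *chord*: $d=1$ and $p$ is the midpoint of $[a_0,a_1]$.
- A *tripod*: $d=2$, the anchors are not collinear, and $p$ lies in their plane, but neither on their circumcircle nor on a line through two of them.
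- A *lift*: $\mathcal F$ spans $\mathbf R^{d-1}$ and $p\in\mathbf R^d\setminus\mathbf R^{d-1}$. Any $d$ anchors are affinely independent, and the anchors do not lie on a sphere.

In each case there is a relation $\sum c_i(p-a_i)=0$, unique up to a factor, and
$$c_i\ne0\ \text{ for all } i,\qquad\sum c_i|p-a_i|^2\ne0.\tag{2.2}$$
The last inequality expresses the condition on circles and spheres. For chords and tripods we have $\sum c_i\ne0$. For a lift, the vectors $p-a_i$ span $\mathbf R^d$. We give the new bars the stress $\xi_i^0=c_i|p-a_i|$.

A *truss* is obtained from an admissible ladder, its level $0$, by adding finitely many stars in succession, its levels $1,\dots,K$. It is *full* if it spans $\mathbf R^N$.

**Proposition 2.2.** *For every $B>0$, each nonempty compact connected set $\Sigma\subset\mathbf R^N$ is a Hausdorff limit of translates of full trusses.*

*Proof.* We may assume $0\in\Sigma$. Let $U$ be the open $\varepsilon$-neighbourhood of $\Sigma$, which is connected. It suffices to find a full truss in $U$ that passes close to each point of a given finite subset of $U$.

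If $N=2$, join these points by a polygonal tree in $U$. Apply Lemma 2.1(i) to the smooth boundary of a thin neighbourhood of the tree.

Let $N\ge3$, and suppose that a truss $\mathcal F\subset U$ spanning $\mathbf R^j$, $j\ge3$, has been built. Let $x\in U\cap\mathbf R^j$, and let $\alpha$ be a direction in $\mathbf R^j$. We call $(x,\alpha)$ *available* if the following holds. Every continuation of $\mathcal F$ can be continued further, by chords and tripods in $U\cap\mathbf R^j$, so as to contain a bar in $\mathbf R^j$ that passes as close as we wish to $x$, in a direction as close as we wish to $\alpha$. Availability is preserved when $\mathcal F$ is continued or $j$ is increased. We record four rules.

(a) *Suppose that $(x_0,\alpha_0)$ and $(x_1,\alpha_1)$ are available and define skew lines, and that $[x_0,x_1]\subset U$ makes angles greater than $60^\circ$ with both. Then $(x,x_1-x_0)$ is available for all $x\in[x_0,x_1]$.*

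Create the two hosts, which are still skew. A point off their lines lies on at most one line meeting both. Hence almost every chord between the hosts misses the other bars.

(b) *Suppose that $p,a_0,a_1,a_2$ have the shape of a tripod contained in $U$, and that $(a_i,\alpha_i)$ is available for some $\alpha_i$ making an angle greater than $60^\circ$ with the plane of the tripod. Then $(p,a_i-p)$ is available.*

Create the three hosts. They are transversal to the plane, so the plane through a generic choice of anchors contains no bar. It therefore meets the truss in finitely many points. A generic centre near $p$ in this plane gives a tripod.

(c) *If a relatively open set $V\subset U\cap\mathbf R^j$ carries a continuous field $\alpha(x)$ of available directions, then all pairs over $V$ are available.*

Small symmetric tripods centred at $x$, in planes orthogonal to $\alpha(x)$, make every direction orthogonal to $\alpha(x)$ available. Given any direction $\beta$, choose $\alpha'$ orthogonal to both $\alpha(x)$ and $\beta$. Extend it near $x$ to a continuous field orthogonal to $\alpha(\cdot)$, and repeat the argument.

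(d) *If all pairs over one ball are available, then so are all pairs over the component of $U\cap\mathbf R^j$ that contains it.*

Suppose that all pairs over $B_\rho(x)$ are available and that $B_{2\rho}(x)\subset U$. Let $\rho/2<|p-x|<1.05\rho$. Three coplanar rays from $p$, at angles $0$ and $\pm70^\circ$ to $x-p$, all meet $B_\rho(x)$. Choosing generic anchors on them, we see from (b) that $(p,x-p)$ is available. By (c), all pairs over $B_{1.05\rho}(x)$ are available. Iteration and a chain of balls prove (d).

We now argue by induction on $j$. Start in $B_\varepsilon(0)$ with the ladder of Lemma 2.1(ii), with $4\mid q$, and with sides whose midpoints are $(\pm R/2,0)$ and $(0,\pm R)$. Use these four points as the anchors of a lift with $p=(0,0,z)$ and $z>0$ small.

The new bar ending at $(0,R,0)$ passes over the inner side through $(0,R/2,0)$. These two bars are skew, and their common perpendicular meets both in interior points. The chords near that perpendicular sweep out an open subset of $\mathbf R^3$. By (a), (c) and (d), all pairs over $B_\varepsilon(0)\cap\mathbf R^3$ are available.

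Suppose this holds in $\mathbf R^j$, with $j<N$. Choose $j+2$ generic points near
$$\pm\tfrac\varepsilon2e_1,\quad\pm\tfrac\varepsilon2e_2,\quad\tfrac\varepsilon2e_3,\ \dots,\ \tfrac\varepsilon2e_j.$$
Create hosts there, nearly orthogonal to the radial direction, and add a lift with $p=ze_{j+1}$ and $z>0$ small. Let $x_0$ be the midpoint of one new bar. Every $x_1\in\mathbf R^j$ near the projection of $x_0$ carries an available direction orthogonal to this bar, and the two lines are skew. Rule (a) applies to the segments $[x_0,x_1]$, which sweep out a set with interior in $\mathbf R^{j+1}$. Rules (c) and (d) complete the inductive step.

For $j=N$, rule (d) shows that all pairs over $U$ are available. This proves the proposition. ∎

### 2.2. Equilibria of point configurations

A *link law* is a smooth positive function $\psi_*$ on $[1,\infty)$, together with a number $b\in[-B,B]$, such that
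$$\begin{aligned}\log\psi_*&=\log\psi+b+O(r^{-1}),&(\log\psi_*)'&=(\log\psi)'+O(r^{-2}),\\(\log\psi_*)'&=-1+O(r^{-1}),&(\log\psi_*)''&=O(r^{-2}).\end{aligned}\tag{2.3}$$
Here $\psi$ is a fixed reference law, itself satisfying (2.3) with $b=0$, and the implied constants are fixed. In particular $\psi(r)=e^{-r}r^{O(1)}$.

Let $\mathcal F$ be a full truss, let $1=\kappa_0<\kappa_1<\dots<\kappa_K$, and let $\ell$ be large. For each bar choose an even integer $n_e$ within distance $1$ of
$$\ell^2L_e\big(1+\ell^{-1}\log|\xi_e^0|\big)\quad\text{on level }0,\qquad \ell^2L_e/\kappa_h\quad\text{on level }h\ge1 .$$
Replace $e$ by a chain of $n_e$ *links* between consecutive points. Chains with a common joint share that point. An anchor at the fraction $\vartheta$ of its host $e$ is identified with a point of that chain whose number is an even integer nearest to $\vartheta n_e$. There are $J=O(\ell^2)$ points $y=(y_i)$ in all.

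Give the points signs $\epsilon_i$. They are $+1$ at joints and along chains with $\xi_e^0>0$, and they alternate along chains with $\xi^0_e<0$. The parity choices make this consistent. Give each link a law $\psi_{ij}=-\Psi_{ij}'$, and put
$$W(y)=-\sum_{\text{links }\{i,j\}}\epsilon_i\epsilon_j\Psi_{ij}(|y_i-y_j|).$$

To remove rigid motions, select three noncollinear ladder joints $q_0,q_1,q_2$, and let $q_j$, $j\ge3$, be the joint of the lift into $\mathbf R^j$. After a rigid motion of $\mathbf R^2$, we have $q_0=0$ and $q_j\in\mathbf R^j\setminus\mathbf R^{j-1}$ for $j\geq1$. The *slice* $\mathcal Y$ is the space of configurations in which the point corresponding to $q_j$ lies in $\mathbf R^j$ for each $j$. Near the configurations considered below, $\mathcal Y$ is transversal to the orbits of the Euclidean group.

**Proposition 2.3.** *There is $c_{\mathcal F}>0$, independent of the numbers $\kappa_h$, with the following property. For large $\ell$ and every choice of link laws, there are a critical point $y^*$ of $W|_{\mathcal Y}$ and a number $r_0\in[\ell/2,3\ell/2]$ such that:*

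(i) *The set $(\ell^2r_0)^{-1}\{y_i^*\}$ tends to $\mathcal F$ as $\ell\to\infty$, uniformly in the laws.*

(ii) *The minimal distance between the points is $r_0+O(1)$. Points that are not linked are at distance at least $(1+c_{\mathcal F})r_0$.*

(iii) *The Hessian $H$ of $W|_{\mathcal Y}$ at $y^*$ satisfies $\|H^{-1}\|\lesssim e^{\kappa_Kr_0}$.*

*If the laws depend in a $C^1$ way on parameters, so do $y^*$ and $H$.*

*Proof.* Write $W=\sum W_h$, where $W_h$ contains the links of level $h$. We first find a critical point of each $W_h$ in the points added at level $h$, keeping the earlier points fixed.

*Step 1: chains.* A straight chain is in equilibrium at its interior points if all its links carry the same force. Write this force as $\xi_e\psi(r)$, with $\xi_e$ near $\xi^0_e$. By (2.3), the length of a link with constant $b$ is $r+b-\log|\xi_e|+O(1/r)$. The remainder has derivative $O(1/r)$ in $\xi_e$ and $O(1/r^2)$ in $r$. So the chain has length
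$$n_e\big(r+\bar b_e-\log|\xi_e|+O(1/r)\big),\tag{2.4}$$
where $\bar b_e\in[-B,B]$ is the average of $b$ over its links. On each level we determine $r$ by requiring $\xi_e=\xi^0_e$ for one chosen bar.

*Step 2: the ladder.* Let $v^0$ denote the joints of the given ladder. We look for joints $\ell^2r_0v$ in the slice, and forces $\xi_e\psi(r_0)$, where
$$v=v^0+\dot v/\ell,\qquad\xi=\xi^0+\dot\xi/\ell,\qquad r_0=\ell/\varrho .$$
The equations state that the bars have the lengths (2.4) and that $\xi$ is balanced for displacements in the slice. Divide the length equations by $\ell^2r_0$, and multiply all equations by $\ell$. On compact sets of $(\dot v,\dot\xi,\varrho)$ with $\varrho>0$, the resulting system is $O(1/\ell)$-close in $C^1$ to a square affine system. That system consists of the linearized balance equations and
$$\frac{v^0_e\cdot\dot v_e}{L_e}=L_e\Big(\log|\xi_e^0|+\varrho\big(\bar b_e-\log|\xi_e^0|\big)\Big).\tag{2.5}$$
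Multiplying (2.5) by $\xi^0_e$ and summing gives
$$0=\mathcal V-\varrho(\mathcal V-\mathcal B),\qquad\mathcal B=\sum\xi_e^0L_e\bar b_e.$$
By (L2), $|\mathcal B|\le|\mathcal V|/4$. Hence $1/\varrho\in[3/4,5/4]$.

The linear part of the affine system is invertible. Indeed, for a solution of the homogeneous system the same computation gives $\varrho=0$, so $\dot v$ is a flex. Testing the linearized balance equations with flexes shows that $\dot v\in\ker Q$. By (L1) and the slice condition, $\dot v=0$. Then $\dot\xi$ is a balanced stress, so the normalization gives $\dot\xi=0$.

The implicit function theorem now gives a solution of the exact system, uniformly in the laws.

*Step 3: a star.* After division by $\ell^2r_0$, the anchors $a_i$ of level $h$ are within $O(1/\ell)$ of their positions in $\mathcal F$, by induction and Step 1. We look for a joint $\ell^2r_0p$ and forces $\xi_i\psi(r_h)$, with $r_h=\varrho\kappa_hr_0$. Here $p\in E$, where $E=\mathbf R^d$ for a lift and $E=\mathbf R^N$ otherwise. Up to errors $O(1/\ell)$ in $C^1$, the equations are
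$$|p-a_i|=\varrho L_i,\qquad \Pi_E\sum_i\xi_i\frac{p-a_i}{|p-a_i|}=0,$$
where $\Pi_E$ is the orthogonal projection. With the anchors of $\mathcal F$, the given star solves them, with $\varrho=1$.

Let $\hat v_i$ be the unit vector along $p-a_i$. The linearized length equations read $\hat v_i\cdot\dot p=\dot\varrho L_i$. They imply $\dot\varrho\sum\xi_i^0L_i=0$, so $\dot\varrho=0$ by (2.2), and $\dot p$ is orthogonal to every $\hat v_i$. For a lift this gives $\dot p=0$. For the other stars, the remaining equation is
$$\sum\dot\xi_i\hat v_i+\Big(\sum c_i\Big)\dot p=0,$$
which again gives $\dot p=0$. Finally $\dot\xi=0$ by the normalization. The implicit function theorem gives a solution with $r_h=\kappa_hr_0+O(1)$.

*Step 4: the Hessian on one level.* We claim that the Hessian of $W_h/\psi(r_h)$ in the points of level $h$ has an inverse of norm $\lesssim1$.

For one link, the Hessian in the link vector has an eigenvalue comparable to $-\operatorname{sgn}\xi_e$ along the chain. Its eigenvalues across the chain are comparable to $\ell^{-1}\operatorname{sgn}\xi_e$. The signs are the same for all links of a chain. With the ends fixed, the Hessian in the interior points is thus, in each direction, a weighted discrete Dirichlet Laplacian. Its inverse has norm $\lesssim1$.

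The Schur complement is the Hessian, in the joints, of the energy of straight chains. Steps 2 and 3 give a bounded inverse for the equivalent system of length and balance equations. The variables used there are related to the joints, and to the forces divided by the fixed number $\psi(r_h)$, by a map whose Jacobian and inverse Jacobian have norm $\lesssim1$. The claim follows.

*Step 5: coupling the levels.* Let $\bar y$ be the configuration just constructed. Divide the components of $\nabla(W|_{\mathcal Y})$ belonging to level $h$ by $\psi(r_h)$. The resulting map is exponentially small in $\ell$ at $\bar y$, because each later level is exponentially weaker.

Up to exponentially small terms, its derivative at $\bar y$ is block triangular, with the diagonal blocks of Step 4. So the inverse derivative has norm $\lesssim1$. The second derivative has norm $\lesssim1$ near $\bar y$. The contraction principle gives a zero $y^*$ exponentially close to $\bar y$. This proves (i), (iii) and the dependence on parameters.

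For (ii), all links have length at least $r_0-C$. Two points on chains meeting at an angle $\alpha$, at distances $x,x'\ge r_0-C$ from the junction, are at distance at least $\sqrt{2xx'(1-\cos\alpha)}$. All these angles converge to the angles of $\mathcal F$, which exceed $60^\circ$. Unlinked points on one chain are at distance at least $2r_0-C$, and chains of disjoint bars are at distance of order $\ell^3$. ∎

### 2.3. A critical point lemma

**Lemma 2.4.** *Let $T$ be a compact subset of a $C^1$ manifold. Let $D_0,D_1,D_2$ be closed Euclidean balls centred at the origin, and let $E(t,\zeta_0,\zeta_1,\zeta_2)$ be $C^1$ near $T\times D_0\times D_1\times D_2$. On this set, assume that*
$$\zeta_0\cdot\nabla_{\zeta_0}E>0\ \text{ if }\zeta_0\in\partial D_0,\qquad\zeta_j\cdot\nabla_{\zeta_j}E<0\ \text{ if }\zeta_j\in\partial D_j\quad(j=1,2).$$
*Assume also that, for some $t_0\in T$, the number $E_0=\max E(t_0,\cdot)$ is less than every value of $E$ with $t\in\partial T$. Then $E$ has a critical point in this set with $E\le E_0$.*

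*Proof.* Suppose not. A partition of unity gives a locally Lipschitz vector field $V$ near the compact set $\{E\le E_0\}$ with $dE(V)\le-1$. By the sign conditions, we can make $V$ point strictly inward on $\partial D_0$ and strictly outward on $\partial D_1$ and $\partial D_2$.

A trajectory starting in $\{t_0\}\times\{0\}\times D_1\times D_2$ cannot reach $\partial T$. It therefore exits in finite time through $\partial(D_1\times D_2)$, and the exit time is continuous. This gives a retraction of $D_1\times D_2$ onto its boundary, which is impossible. ∎

## 3. Reduction to finite dimensions

### 3.1. Least energy solutions

Suppose that $f(\zeta_1)\le0$ for some $\zeta_1\ge\zeta$. Modify $f$ beyond $\zeta_1$ so that it is bounded, still satisfies (F0), and obeys $f(t)<a^st$ there. By the maximum principle, solutions of the modified equation satisfy $|u|\leq\zeta_1$, so they solve (1.1). We may therefore assume that $f(t)=o(t^{2_s^*-1})$ at infinity.

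Put $\lambda=f'(0)$, $g(t)=f(t)-\lambda t$ and $\mathcal L=(-\Delta+a)^s-\lambda$. Then $|g'(t)|\le C|t|^\gamma$ on bounded sets. Let $G_k$ be the fundamental solution of $-\Delta+k^2$. For $s<1$ we have the Stieltjes representation
$$\frac1{z^s-\lambda}=\mathbf 1_{\{\lambda>0\}}\frac{\lambda^{1/s-1}}{s\,(z-\lambda^{1/s})}+\frac1\pi\int_0^\infty\frac{\tau^s\sin\pi s}{|\tau^se^{i\pi s}-\lambda|^2}\,\frac{d\tau}{z+\tau}.$$
Consequently, for every $s\in(0,1]$, the fundamental solution of $\mathcal L$ has the form
$$G=\int G_k\,d\nu(k),\qquad\nu\ge0,\qquad\int k^{-2}d\nu<\infty .$$
After rescaling $x$, we may assume $\min\operatorname{supp}\nu=1$. Near $k=1$, the measure $\nu$ is either an isolated atom or has a density comparable to $(k-1)^{s}$ or to $(k-1)^{-s}$. In particular,
$$G>0,\qquad G(x)\le Ce^{-|x|}\ \ (|x|\ge1),\qquad\int Ge^{\beta|x|}dx<\infty\ \ (\beta<1).\tag{3.1}$$

Let $P(u)=\frac d{d\theta}I(u(\cdot/\theta))|_{\theta=1}$ be the Pohozaev functional, and let $m>0$ be the mountain pass level of $I$ on radial functions. We use the following known facts.

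**(G)** *The set of radial critical points of $I$ with $P=0$ and $I=m$ is nonempty and compact in $H^s$. Moreover, $I(u)\ge m$ whenever $u\in H^s\setminus\{0\}$ and $P(u)=0$.*

For $s=1$, see [HIT, JT]. For $s<1$, the first assertion follows from [I2, Theorem 2.3] and the compactness result [I1, Propositions 3.1 and 3.2]. For the second, $\theta^{1-N}\frac d{d\theta}I(u(\cdot/\theta))$ is strictly decreasing, as one sees from the symbol. So the dilation path of $u$ has its maximum at $u$ and reaches negative energy. Schwarz symmetrization does not raise the energy along this path [AL].

By standard regularity, the critical points in (G) are uniformly bounded, have Hölder continuous gradients, and tend to zero uniformly at infinity. Iterating $w=G*g(w)$ and $\nabla w=G*(g'(w)\nabla w)$, with the help of (3.1), gives $|w|+|\nabla w|\le Ce^{-|x|}$.

**Lemma 3.1.** *Let $w$ be one of these critical points.*

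(i) *$P'(w)\ne0$, and $I''(w)\ge0$ on $\ker P'(w)$.*

(ii) *One of $\pm w$ is positive and strictly decreasing in $|x|$.*

(iii) *On functions with zero spherical means, $I''(w)\ge0$, and its kernel is spanned by the $\partial_jw$.*

(iv) *$I''(w)$ has a radial negative direction.*

*Proof.* The equation gives $P'(w)=2s\Delta(-\Delta+a)^{s-1}w\ne0$. Since $w$ is a critical point of $I$ and minimizes $I$ on $\{P=0\}\setminus\{0\}$, (i) follows by expanding along curves of bounded functions in this hypersurface.

The functional $P'(w)$ vanishes on functions with zero spherical means, so $I''(w)\ge0$ on them. This applies to functions that are odd with respect to a hyperplane $e^\perp$. On this class, replacing a function by its absolute value on one half-space does not raise the quadratic form. The Perron–Frobenius argument shows that the kernel in this class has dimension at most one, and that a nonzero element has a strict sign on the half-space. The kernel contains $\partial_ew$, which proves (ii).

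Now let $v$ lie in the kernel in (iii) and be orthogonal to all $\partial_jw$. Its odd part with respect to each $e^\perp$ is a multiple of $\partial_ew$, so it vanishes. Hence $v$ is radial and $v=0$.

Finally, the zero mode $\partial_1w$ changes sign, so $0$ is not the lowest eigenvalue. Together with (iii), this gives (iv). ∎

Let $\mathcal S$ be the compact set of positive critical points in (G). Fix $\beta_0\in(1/(1+\gamma),1)$. Let $X$ be the space of continuous functions with norm $\sup e^{\beta_0|x|}|u|$. Then $\mathcal S$ is compact in $X$.

Choose $C_1$ so that $|g'(u)|\le V:=C_1e^{-\gamma\beta_0|x|}$ on a ball of $X$ containing $\mathcal S$ in its interior. The form $\int Vv^2$ is compact. Hence there are linearly independent radial functions $\chi_1,\dots,\chi_M\in C_0^\infty$ such that, with $\pi(v)=(\int v\chi_b)_{b\le M}$,
$$\int Vv^2\le\tfrac12\langle\mathcal Lv,v\rangle\quad\text{for radial }v\text{ with }\pi(v)=0.\tag{3.2}$$
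Take also a nonzero radial nonincreasing $\chi_0\in C_0^\infty$, and put $\chi_{M+j}=\partial_j\chi_0$ for $1\le j\le N$. Below, the index $b$ ranges over $1,\dots,M+N$ unless stated otherwise.

**Lemma 3.2.** *On a bounded neighbourhood $\mathcal O$ of $\pi(\mathcal S)$ there is a $C^1$ family of radial functions $w_t\in X$ with $\pi(w_t)=t$ and $w_{\pi(w)}=w$ for $w\in\mathcal S$. The function $\Phi(t)=I(w_t)$ is $C^2$, and*
$$\mathcal Lw_t=\sigma_t:=g(w_t)+\sum_{b\le M}\partial_b\Phi(t)\chi_b,\qquad|w_t|+|\nabla w_t|\le Ce^{-|x|}.$$
*Moreover:*

(i) *For $t\in\overline{\mathcal O}$, the problem $\mathcal L\phi-g'(w_t)\phi=\sum\mu_b\chi_b$, with $\int\phi\chi_b=0$ for all $b$, has only the trivial solution $(\phi,\mu)\in H^s\times\mathbf R^{M+N}$.*

(ii) *There are a $C^1$ hypersurface $\mathcal M\supset\pi(\mathcal S)$, a smooth transversal field $e$, and a compact neighbourhood $T_0$ of $\pi(\mathcal S)$ in $\mathcal M$, such that $\Phi\ge m$ on $T_0$, with equality exactly on $\pi(\mathcal S)$. For $t\in T_0$ and small $\tau$,*
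$$\tau\,\partial_\tau\Phi(t+\tau e(t))\le-\tau^2/C.$$

*Proof.* For $w\in\mathcal S$, the matrix $\int\partial_i\chi_0\,\partial_jw$ is a positive multiple of the identity. By (3.2) and Lemma 3.1(iii), $I''(w)$ is therefore positive definite on the functions orthogonal to all $\chi_b$. This gives (i) on $\pi(\mathcal S)$.

The Fredholm alternative and the implicit function theorem in $X$ give radial solutions of
$$u=G*\Big(g(u)+\sum_{b\le M}\mu_b\chi_b\Big),\qquad\pi(u)=t,$$
near each $w\in\mathcal S$. By (3.2), two such solutions with the same $t$ coincide, so the local families fit together. Differentiating $I(w_t)$ gives $\mu=\nabla\Phi$. The decay follows as before, and (i) persists after shrinking $\mathcal O$.

Put $p(t)=P(w_t)$. At points of $\pi(\mathcal S)$ we have $\Phi''\ge0$ on $\ker dp$, by Lemma 3.1(i). The derivatives $\partial_{t_b}w_t$ are $I''$-orthogonal to the radial part of $\ker\pi$, on which $I''$ is positive. Thus Lemma 3.1(iv) shows that $\Phi''$ has a negative eigenvalue. It has exactly one, and $dp$ does not vanish on its eigenvector. Orienting this eigenvector and smoothing it, we obtain a field $e$ with $\Phi''[e,e]<0$ and $dp(e)>0$ near $\pi(\mathcal S)$.

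Let $\mathcal M=\{\nabla\Phi\cdot e=0\}$. Near $\pi(\mathcal S)$ this is a $C^1$ hypersurface transversal to $e$, and the inequality in (ii) holds. For $t\in\mathcal M$ close to $\pi(\mathcal S)$, the function $p(t+\tau e(t))$ vanishes at some small $\tau$. By (G),
$$\Phi(t)\ge\Phi(t+\tau e(t))+\tau^2/C\ge m+\tau^2/C.$$
If $\Phi(t)=m$, then $\tau=0$, so $P(w_t)=0$. Also, $t$ is a local minimum on $\mathcal M$, so $\nabla\Phi(t)=0$. Hence $w_t\in\mathcal S$. ∎

For $k$ close to $1$, define $A_t(k)=\int\sigma_t(x)e^{kx_1}dx$.

**Lemma 3.3.** *After shrinking $\mathcal O$, there is $c\in(0,\gamma/2)$ such that $A_t$ is positive and bounded away from zero on $[1,1+c]$. It is a $C^1$ function of $t$ with values in $C^1[1,1+c]$. With*
$$\Psi_{t,t'}(r)=\int_{[1,1+c]}A_t(k)A_{t'}(k)G_k(r)\,d\nu(k),$$
*we have*
$$\big|\nabla\big(G*\sigma_t*\sigma_{t'}-\Psi_{t,t'}(|\cdot|)\big)(x)\big|\le Ce^{-(1+c/2)|x|}\qquad(|x|\ge1).\tag{3.3}$$
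*For any $B>0$, the functions $\psi_\alpha=-\int_{[1,1+c]}\alpha(k)G_k'\,d\nu(k)$ with $\|\log\alpha\|_{C^1}\le B$ are link laws. Here $b=\log\alpha(1)$, and the reference law corresponds to $\alpha\equiv1$.*

*Proof.* Take $c$ with $(1+\gamma)\beta_0>1+2c$. The map $t\mapsto\sigma_t$ is $C^1$ for the weight $e^{(1+\gamma)\beta_0|x|}$, which gives the regularity of $A_t$. For positivity, it suffices to show $A_{\pi(w)}(1)>0$ for $w\in\mathcal S$, and then to shrink $c$ and $\mathcal O$.

Let $1-\gamma/2<k<1$ and put $p_k=(a-k^2)^s-\lambda>0$. Then $A_{\pi(w)}(k)=p_k\int we^{kx_1}$. Choose $V_1=Ce^{-\gamma|x|}$ so that $g(w)+V_1w>0$, and put
$$z=\big(e^{kx_1}-G*(V_1e^{kx_1})\big)_+ .$$
Kato's inequality gives $(\mathcal L+V_1)z\le p_ke^{kx_1}$. Testing with $w$, we obtain
$$A_{\pi(w)}(k)\ge\int z\,(g(w)+V_1w).$$
Since $G*(V_1e^{kx_1})\le Ce^{(1-\gamma)|x|}$, we have $z\ge1$ on a fixed ball far out on the positive $x_1$-axis. Letting $k\to1$ proves positivity.

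Put $\sigma=\sigma_t*\sigma_{t'}$. This function is radial, and both $\sigma$ and $\nabla\sigma$ decay at an exponential rate greater than $1+2c$. Let $E_k$ be the spherical mean of $e^{kx_1}$. For $k\le1+c$ we have $\int\sigma E_k=A_t(k)A_{t'}(k)$, and Newton's formula gives
$$G_k*\sigma(x)-G_k(x)\int\sigma E_k=\int_{|y|>|x|}\sigma(y)\big(E_k(x)G_k(y)-G_k(x)E_k(y)\big)dy .$$
The right side and its gradient are $O(e^{-(1+2c)|x|})$. For $k>1+c$ we have $|G_k*\nabla\sigma|\le Ck^{-2}e^{-(1+c/2)|x|}$. Integrating in $\nu$ gives (3.3).

Finally, on $[1,1+c]$ we can write $-G_k'(r)=r^{(1-N)/2}e^{-kr}Z(k,r)$, where $Z\asymp1$ and $\partial_r^jZ=O(r^{-j-1})$ for $j=1,2$. By the behaviour of $\nu$ near $1$, the $j$-th moment of $k-1$ under the probability measure proportional to $e^{-kr}d\nu(k)$ is $O(r^{-j})$. Differentiating under the integral sign gives (2.3). ∎

From now on we fix $B$ with $\|\log(A_tA_{t'})\|_{C^1}\le B$ for all $t,t'\in\mathcal O$.

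### 3.2. Sums of many profiles

Consider $J\le\ell^3$ points $y_i$ whose minimal distance $r$ lies in $[\ell/3,2\ell]$, together with signs $\epsilon_i$ and parameters $t_i\in\mathcal O$. Put
$$w_i=\epsilon_iw_{t_i}(\cdot-y_i),\qquad U=\sum w_i,\qquad d(x)=\min_i|x-y_i|.$$

**Proposition 3.4.** *For large $\ell$ there is a $C^1$ family $u=u(y,t)\in H^s\cap L^\infty$ with $\|u-U\|_\infty\lesssim e^{-r/2}$ and the following properties. The function $\mathcal E(y,t)=I(u)$ is invariant under rigid motions of $y$. At its critical points, $u$ solves* (1.1). *Moreover,*
$$\Big|\mathcal E-\sum_i\Phi(t_i)\Big|\lesssim e^{-r/2},\qquad|\nabla_{t_i}\mathcal E-\nabla\Phi(t_i)|\lesssim e^{-r},\tag{3.4}$$
$$\Big|\nabla_y\Big(\mathcal E+\sum_{i<j}\epsilon_i\epsilon_j\Psi_{t_i,t_j}(|y_i-y_j|)\Big)\Big|\lesssim e^{-(1+c/2)r}.\tag{3.5}$$

*Proof.* We solve
$$\mathcal Lu=g(u)+\sum_i\Theta_i,\qquad\Theta_i=\epsilon_i\sum_b\mu_{i,b}\chi_b(\cdot-y_i),\qquad\int(u-w_i)\chi_b(\cdot-y_i)=0\tag{3.6}$$
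for $(u,\mu)$. Write $\sigma_i=\mathcal Lw_i=g(w_i)+\theta_i$. Put $\beta=1-\gamma$ and
$$\omega=e^{\beta\min\{d,\,r-d\}},\qquad\|\phi\|_*=\sup|\phi|/\omega .$$
Since $\log\omega$ is $\beta$-Lipschitz, (3.1) gives $G*\omega\le C\omega$.

*Step 1: the linear problem.* Suppose that $\phi=G*(g'(U)\phi+h+\sum\Theta_i)$, with $\Theta_i$ of the above form. We claim that
$$\|\phi\|_*+\max|\mu_{i,b}|\le C\Big(\|h\|_*+\max\Big|\int\phi\chi_b(\cdot-y_i)\Big|\Big).\tag{3.7}$$
If not, there is a sequence with $\ell\to\infty$ along which the left side equals $1$ and the data tend to zero. Translate by any sequence of centres. A subsequence converges locally uniformly to a solution of the integral form of the problem in Lemma 3.2(i), bounded by $e^{\beta|x|}$.

Since $|g'(w_t)|\le Ce^{-\gamma|x|}$, iteration of the integral equation shows that the limit decays exponentially. So it is trivial. Hence $\mu\to0$, and $\phi\to0$ uniformly on $\{d\le R\}$ for every $R$. On $\{d\ge R\}$ we have $|g'(U)|\le Ce^{-\gamma R}+o(1)$. The integral equation now gives $\|\phi\|_*\le Ce^{-\gamma R}+o(1)$, a contradiction for large $R$.

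By (3.7) and the Fredholm alternative, the linear problem is uniquely solvable for all data.

*Step 2: the nonlinear problem.* If $y_i$ is the centre nearest to $x$, then $|w_j(x)|\le Ce^{-\max\{d,r-d\}}$ for $j\ne i$. Therefore
$$\Big|g(U)-\sum_jg(w_j)\Big|\lesssim e^{-\gamma d-\max\{d,\,r-d\}}\le e^{-r}\omega .\tag{3.8}$$
The function $U$ satisfies the constraints in (3.6) up to errors $\lesssim e^{-r}$. On $\{\|\phi\|_\infty\le\varepsilon\}$, the map $\phi\mapsto g(U+\phi)-g(U)-g'(U)\phi$ has Lipschitz constant $O(\varepsilon^\gamma)$ for the norm $\|\cdot\|_*$. The contraction principle gives a locally unique solution $u=U+\phi$ of (3.6), with
$$|\phi|\lesssim e^{-r}\omega,\qquad\|\Theta_i-\theta_i\|_{C^1}\lesssim e^{-r}.\tag{3.9}$$
In particular $\|\phi\|_\infty+\|\phi\|_{L^1}\lesssim e^{-r/2}$. The implicit function theorem, in the space with weight $e^{\beta|x|}$, gives $C^1$ dependence on $(y,t)$. Uniqueness gives equivariance under rigid motions.

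Differentiating the constraints, we find
$$\partial_{t_{i,b}}\mathcal E=\mu_{i,b}\quad(b\le M),\qquad\nabla_{y_i}\mathcal E=\int u\nabla\Theta_i .$$
At a critical point, the first identity shows that $\mu_{i,b}=0$ for $b\le M$. The remaining multipliers vanish by the second identity, since the matrix $\int u\,\nabla^2\chi_0(\cdot-y_i)$ is invertible when $\mathcal O$ is small. Thus $u$ solves (1.1).

The second estimate in (3.4) follows from (3.9). For the first, substitute (3.6) into the quadratic part of $I(u)$ and use (3.9).

*Step 3: the force.* Put $v=u-w_i$. Test (3.6) with $\nabla w_i$, and use $\mathcal L\nabla w_i=g'(w_i)\nabla w_i+\nabla\theta_i$. This yields
$$\nabla_{y_i}\mathcal E=\sum_{j\ne i}\int\sigma_j\nabla w_i+\int\mathcal R\,\nabla w_i+\int v\nabla(\Theta_i-\theta_i)+\sum_{j\ne i}\int(\Theta_j-\theta_j)\nabla w_i,$$
where $\mathcal R=g(u)-\sum_jg(w_j)-g'(w_i)v$. The last two terms are $\lesssim e^{-2r}$.

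Let $\rho=|x-y_i|$. We have $|v|\lesssim e^{\rho-r}$ everywhere. Where $\rho\le r/2$, we have $|\mathcal R|\lesssim e^{(1+\gamma)(\rho-r)}$. Where $\rho\ge r/2$, the estimates (3.8) and (3.9) give
$$|\mathcal R|\lesssim e^{-(1+\gamma)r/2}+e^{-\gamma\rho}e^{\rho-r}.$$
Since $|\nabla w_i|\le Ce^{-\rho}$, we obtain $|\int\mathcal R\nabla w_i|\lesssim e^{-(1+\gamma/2)r}$. Finally,
$$\int\sigma_j\nabla w_i=-\epsilon_i\epsilon_j\nabla(G*\sigma_{t_i}*\sigma_{t_j})(y_i-y_j),$$
so (3.3) gives (3.5). ∎

## 4. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Put $\delta_0=\frac12\min_{w\in\mathcal S}w(0)$. By Proposition 2.2, a diagonal argument and the Euclidean invariance of (1.1), it suffices to treat a full truss $\mathcal F$ in place of $\Sigma$. Its ladder is admissible for the constant $B$ fixed after Lemma 3.3.

Put $\eta=\frac18\min\{c,c_{\mathcal F},1\}$, and choose $1=\kappa_0<\dots<\kappa_K<1+\eta/2$. For large $\ell$, take the points, links and signs of Section 2.2, and let $T=T_0^J$.

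For $t\in T$, give the link $\{i,j\}$ the law $-\Psi'_{t_i,t_j}$. Proposition 2.3 provides $y^*(t)$, $r_0(t)$ and $H(t)$. Replacing $A_{t_i}A_{t_j}$ by $(A_{t_i}A_{t_j})^\vartheta$, $0\le\vartheta\le1$, deforms these laws through link laws to ones that do not depend on $t$. The Hessian stays invertible during this deformation. Hence the positive and negative spectral subspaces of $H(t)$ form trivial bundles over $T$. Choose orthonormal frames $S_+(t)$ and $S_-(t)$ for them, of class $C^1$.

For $|\zeta_0|,|\zeta_1|\le e^{-\eta\ell}$ and $\tau\in\mathbf R^J$ with $|\tau|\le e^{-\ell/4}$, define
$$z=S_+(t)\zeta_0+S_-(t)\zeta_1,\qquad E(t,\zeta_0,\zeta_1,\tau)=\mathcal E\Big(y^*(t)+z,\ \big(t_i+\tau_ie(t_i)\big)_i\Big).$$
The change of variables is a local diffeomorphism into $\mathcal Y\times\mathcal O^J$. Since $\mathcal Y$ is transversal to the rigid motions, critical points of $E$ give critical points of $\mathcal E$. We check the hypotheses of Lemma 2.4.

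First, we have
$$|\nabla_zE-H(t)z|\lesssim e^{-r_0-2\eta\ell}.\tag{4.1}$$
Indeed, there are four errors, and each has this bound:

- The remainder in (3.5) is $\lesssim e^{-(1+c/2)r_0}$.
- The unlinked pairs contribute $\lesssim e^{-(1+c_{\mathcal F})r_0}$.
- The change of the link laws caused by $\tau$ contributes $\lesssim|\tau|e^{-r_0}$.
- The Taylor remainder of $\nabla W$ is $\lesssim|z|^2e^{-r_0}$.

On the other hand, by Proposition 2.3(iii), the eigenvalues of $H(t)$ have modulus $\gtrsim e^{-r_0-3\eta\ell/4}$. So (4.1) gives, for large $\ell$,
$$\zeta_0\cdot\nabla_{\zeta_0}E>0\ \text{ if }|\zeta_0|=e^{-\eta\ell},\qquad\zeta_1\cdot\nabla_{\zeta_1}E<0\ \text{ if }|\zeta_1|=e^{-\eta\ell}.$$

Second, Lemma 3.2(ii) and (3.4) give
$$\tau\cdot\nabla_\tau E\le-|\tau|^2/C+C\ell^Ce^{-\ell/2}|\tau|<0\quad\text{if }|\tau|=e^{-\ell/4}.$$

Third, $E=\sum\Phi(t_i)+o(1)$ uniformly. If $t\in\partial T$, then $\sum\Phi(t_i)\ge Jm+\delta_1$, where $\delta_1>0$ does not depend on $\ell$. If all $t_i$ lie in $\pi(\mathcal S)$, then $\sum\Phi(t_i)=Jm$.

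Lemma 2.4 and Proposition 3.4 now give a solution $u$ of (1.1) with $I(u)=Jm+o(1)$. Consequently $\sum(\Phi(t_i)-m)\to0$, so the $t_i$ approach $\pi(\mathcal S)$ uniformly. Thus $u$ is uniformly close to a sum of signed translates of elements of $\mathcal S$. Both signs occur, so $u$ changes sign.

We also have $|u|\le Ce^{-d}+o(1)$ everywhere, and $|u(y_i)|\ge2\delta_0-o(1)$. For $0<\delta<\delta_0$ and large $\ell$, the set $\{|u|\ge\delta\}$ therefore contains all the centres and lies within a distance $C_\delta$ of them. By Proposition 2.3(i), this set converges to $\mathcal F$ after division by $\ell^2r_0$. Finally $J\to\infty$, so $I(u)\to\infty$. ∎

*Proof of Theorem 1.2.* Apply Theorem 1.1 to an $N$-simplex $\Sigma$ whose edge lengths are pairwise different. Its isometry group is trivial.

Let $\Gamma_n$ be the group of isometries preserving the compact set $R_n^{-1}\{|u_n|\ge\delta_0/2\}$. Every sequence with $n$-th term in $\Gamma_n$ is bounded, and each of its limit points preserves $\Sigma$. Hence $\Gamma_n$ converges uniformly to the identity.

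The group $O(N)$ has no nontrivial subgroup in a small neighbourhood of the identity. So, for large $n$, the group $\Gamma_n$ consists of translations. A translation preserving a nonempty compact set is the identity. Thus no nontrivial isometry preserves $|u_n|$. ∎
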